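\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{The maximum size of the vertical decomposition\\
of a convex polytope and of a hyperplane arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to an additive constant in the exponent, the maximum number
of cells in the vertical decomposition of an arrangement of $n$ hyperplanes in
$\reals^d$. For fixed $d\ge5$ this number was known to lie between
$\Omega(n^d)$ and $O(n^{2d-4})$. We show that a single convex polytope with $n$
facets can have $\Omega(n^{2d-12})$ cells, so no bound close to $n^d$ holds in
any dimension $d\ge13$. We also lower the upper bound to
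$O(n^{2d-5}\log^2n)$, which in five dimensions is optimal up to the logarithmic
factor. For a single polytope the maximum is $\Theta(n^{d-1})$ when $d\le6$, and
$O(n^{2d-7})$ when $d\ge6$. The upper bounds come from applying the Cayley trick
to the floors and the ceilings of a cell. The lower bounds are attained by
polytopes whose inequalities are chosen on parabolas at widely separated scales.

\bigskip\noindent
\textit{Key words:} vertical decomposition, hyperplane arrangements, convex
polytopes, Cayley trick, Minkowski sum, zone theorem

\medskip\noindent
\textit{2020 MSC:} 52C35, 52C45, 52B05, 68U05
\end{abstract}

\section{Introduction}

Vertical decomposition cuts the cells of a hyperplane arrangement in $\reals^d$
into box-like pieces, each defined by at most $2d$ of the hyperplanes. This
paper is about the largest possible number of pieces.

The small defining sets make the scheme well suited to random sampling. It is
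used to construct cuttings, to locate points in high dimensions, and to build
linear decision trees; see \cite{EHKS20} and the references there. The size of
the resulting structures depends on the number of pieces. An arrangement has
only $O(n^d)$ cells, and it has long been asked whether its vertical
decomposition is of roughly the same size. The answer was known only for
$d\le4$.

\paragraph{Preliminaries.}
The dimension is fixed throughout, and implied constants may depend on it.
For a polytope $P$, let $m(P)$ be its number of facets and $|P|$ its number of
\emph{flags}, that is, of maximal chains of faces. We use three standard facts.
\begin{itemize}
\item[(P1)] A $D$-polytope with at most $n$ facets has $O(n^{\fl{D/2}})$ faces
\cite{McM70}.
\item[(P2)] Describe a full-dimensional polytope $P\subset\reals^D$ by
inequalities, possibly redundant, and change their constant terms by small
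generic amounts. The result is a simple polytope $P'$, with exactly $j$ tight
inequalities on each face of codimension $j$, whose normal fan refines that of
$P$ \cite[Section~2.3]{DRS10}. Hence $m(P)\le m(P')$ and
$|P|\le|P'|=D!\,f_0(P')$, where $f_0$ counts vertices. With (P1), this gives
$|P|=O(m(P)^{\fl{D/2}})$.
\item[(P3)] A simple pointed $D$-polyhedron has at most twice as many vertices
as faces of codimension $\fl{D/2}$. Indeed, for a generic linear function,
every vertex is the top or the bottom vertex of such a face \cite{Sei95}.
\end{itemize}

Let $P\subset\reals^d$ be a $d$-polytope. Call the first coordinate direction
\emph{vertical}, and write $\bar F$ for the vertical projection of a set $F$ to
$\reals^{d-1}$. A non-vertical facet is a \emph{floor} if $P$ lies above it, and
a \emph{ceiling} otherwise. If $F$ is a floor, $G$ is a ceiling, and
$\bar F\cap\bar G$ has dimension $d-1$, we call $\bar F\cap\bar G$ a
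\emph{derived polytope} of $P$. The \emph{vertical decomposition} of $P$ is
obtained by decomposing every derived polytope recursively, with the next
coordinate as the vertical one, and lifting each piece to the part of $P$
between $F$ and $G$. Its number of cells is therefore
\[
  V(P)=\sum_{R\text{ derived from }P}V(R)\quad(d\ge2),\qquad V(P)=1\quad(d=1).
\]
An arrangement is decomposed one full-dimensional cell at a time. Let $V_d(n)$
be the maximum of $V(P)$ over $d$-polytopes with at most $n$ facets, and let
$A_d(n)$ be the corresponding maximum for arrangements of at most $n$
hyperplanes.

Unbounded cells, where a floor or a ceiling may lie at infinity, need no
separate treatment. Intersect them with a box $|x_j|\le B_j$, where
$B_1\gg B_2\gg\dots\gg B_d\gg1$. The top and the bottom of the box meet no
non-vertical hyperplane of the arrangement. Hence the new derived polytopes are
the old ones intersected with the projected box, and by induction no piece is
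lost. At the price of $2d$ more hyperplanes, we may thus let $A_d(n)$ count only
the pieces of bounded cells.

\paragraph{Previous work.}
Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS91} defined the scheme for
algebraic surfaces in any dimension, and bounded its size by roughly
$n^{2d-3}$. Koltun \cite{Kol04a} improved this to $O(n^{2d-4+\varepsilon})$ for
$d\ge4$. For hyperplanes, Guibas, Halperin, Matou\v{s}ek and Sharir
\cite{GHMS95} proved $A_4(n)=O(n^4\log n)$, and Koltun \cite{Kol04b} removed the
logarithm. This left
\[
  A_d(n)=\Omega(n^d),\qquad A_d(n)=O(n^{2d-4}),\qquad d\ge5.
\]
Ezra, Har-Peled, Kaplan and Sharir \cite{EHKS20} studied how the bounds for
hyperplanes and for a single cell depend on $d$. Agarwal, Ezra and Sharir
\cite{AES23,AES26} obtained nearly tight bounds for substructures of
arrangements in three and four dimensions. In \cite{AES23} they describe the
general upper bounds as strongly suspected to be far from optimal for $d\ge5$,
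and their improvement as a major thirty-year-old problem. For hyperplanes we
know of no earlier improvement of either displayed bound. The values
$V_2(n)=\Theta(n)$ and $V_3(n)=\Theta(n^2)$ are classical.

Our method comes from the work of Karavelas, Konaxis and Tzanaki \cite{KKT12} on
Minkowski sums of three polytopes, which continues \cite{KT12}. They count
simultaneous choices of faces of the summands as faces of one Cayley polytope
\cite{HRS00}. They then make as many choices as possible occur, by placing the
summands on moment-like curves scaled by different powers of one small
parameter. We use both ideas, with the floors and the ceilings as summands.

\paragraph{Overview.}
Our main result, stated in full as Theorem~\ref{thm:final}, is the following:
\[
\begin{aligned}
  V_d(n)&=\Theta(n^{d-1}) &&\text{for }2\le d\le6,\\
  V_d(n)&=\Omega(n^{2d-12})\ \text{ and }\ V_d(n)=O(n^{2d-7}) &&\text{for }d\ge6,\\
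  A_d(n)&=\Omega(n^{2d-12})\ \text{ and }\ A_d(n)=O(n^{2d-5}\log^2n) &&\text{for }d\ge5.
\end{aligned}
\]
Thus the size is close to $n^d$ for $d=5$, the first open case, and polynomially
larger for every $d\ge13$. The lower bounds hold in general position, and for
arrangements they cannot be avoided by a change of coordinates.

In Section~\ref{sec:cayley} we realize all derived polytopes of $P$ as faces of
one polytope of dimension $d+1$. In Section~\ref{sec:recur} we set up
recurrences in the dimension and prove a weighted zone theorem. The upper
bounds follow in Section~\ref{sec:ub}. Section~\ref{sec:lb} contains the
constructions, and Section~\ref{sec:concl} lists what remains open.

\section{The Cayley trick}
\label{sec:cayley}

Write the points of $\reals^d$ as $(y,z)$, with $y$ vertical. Let $P$ be a
bounded set given by affine inequalities $g\ge0$, which we call \emph{rows}.
Choose a row $f$ in which $y$ has a positive coefficient, and a row $c$ in which
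it has a negative one. Write their zero sets as $y=\varphi^-(z)$ and
$y=\varphi^+(z)$. \emph{Eliminating $y$} with $f$ and $c$ means forming the
following system in $z$:
\begin{itemize}
\item the row $\varphi^+-\varphi^-$;
\item each row $g\ne f,c$, with $y$ replaced by $\varphi^-$ if its coefficient
in $g$ is non-negative, and by $\varphi^+$ otherwise.
\end{itemize}

\begin{lemma}\label{lem:elim}
Let $R$ be the solution set of this system. If $R$ has an interior point at
which $\varphi^-<\varphi^+$, then $P$ is full-dimensional, $f$ and $c$ define a
floor and a ceiling, and $R$ is their derived polytope. Every derived polytope
arises in this way, and has fewer facets than $P$.
\end{lemma}

\begin{proof}
The system says that $\varphi^-(z)\le\varphi^+(z)$, and that every row is
non-negative at the end of the segment $[\varphi^-(z),\varphi^+(z)]$ where it is
smallest. So $R$ is the set of $z$ for which both $(\varphi^-(z),z)$ and
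$(\varphi^+(z),z)$ lie in $P$. All claims follow, the last one because the new
system has one row fewer than the old.
\end{proof}

The lower boundary of $P$ is the graph of a function
$\max_i\langle p_i,(z,1)\rangle$, and the upper boundary is the graph of
$-\max_j\langle q_j,(z,1)\rangle$. The two maxima are the support functions of
$P_1=\operatorname{conv}\{p_i\}$ and $P_2=\operatorname{conv}\{q_j\}$. Derived
polytopes therefore correspond to vertices of the Minkowski sum $P_1+P_2$. If we
give the floors and the ceilings separate vertical variables, their rows become,
up to signs, the points of the Cayley embedding of $P_1$ and $P_2$. We use the
Cayley trick in this polar form, and define
\[
  Q(P)=\{(a,b,z)\in\reals^{d+1} : (a,z)\in P,\ (b,z)\in P\}.
\]
This is a $(d+1)$-polytope with at most $2m(P)$ facets. Its section by the
hyperplane $a=b$ is a copy of $P$.

\begin{lemma}\label{lem:cayley}
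For every $d$-polytope $P$, summing over its derived polytopes,
\[
  \sum_R|R|\le|Q(P)|=O\bigl(m(P)^{\fl{(d+1)/2}}\bigr).
\]
\end{lemma}

\begin{proof}
Let $R$ come from the floor $F$ and the ceiling $G$. The conditions
$(a,z)\in F$ and $(b,z)\in G$ define a face of $Q(P)$ that projects bijectively
onto $R$. Different derived polytopes give different faces of dimension $d-1$,
and each flag of such a face extends to a flag of $Q(P)$. Now apply (P1) and
(P2).
\end{proof}

In six dimensions we apply the trick twice. Doing so directly gives a polytope
of dimension ten, and the next lemma saves one dimension.

\begin{lemma}\label{lem:twice}
Let $P$ be a $6$-polytope with $m$ facets. Then $\sum_R|Q(R)|=O(m^4)$, where $R$
ranges over the derived polytopes of $P$.
\end{lemma}

\begin{proof}
Consider the polytope $Q^*\subset\reals^{10}$ with variables $z\in\reals^4$,
$b_\rho$ and $a_{\sigma\rho}$, where $\sigma,\rho\in\{-,+\}$, defined by
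requiring that all four \emph{corners} $(a_{\sigma\rho},b_\rho,z)$ lie in $P$.
It has $m$ rows for each corner, one for each facet of $P$.

Let $R$ be derived from the rows $f$ and $c$. Make $f$ tight at the two corners
with $\sigma=-$, and $c$ tight at the two with $\sigma=+$. This defines a face
of $Q^*$ isomorphic to $Q(R)$, and no other row is tight in its relative
interior.

Perturb the $4m$ constant terms as in (P2). The face becomes a simple
$6$-polytope. By (P2) and (P3), $|Q(R)|$ is at most a constant times the number
of faces of codimension three of this $6$-polytope. At a relative interior point
of such a face exactly seven rows are tight: the four above and three more.

Some corner $(\sigma,\rho)$ carries none of the three additional rows. Delete
the variable $a_{\sigma\rho}$ and the $m$ rows of that corner. We obtain a point
of one of four fixed $9$-polytopes, at which exactly six rows are tight. These
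six include a copy of $f$, a copy of $c$, and the three additional rows. So the
smallest face containing the point determines $R$ and the original face, up to
$O(1)$ possibilities. By (P1), the four $9$-polytopes have $O(m^4)$ faces.
\end{proof}

\section{Recurrence relations}
\label{sec:recur}

The first recurrence is the usual one \cite{CEGS91,EHKS20}.

\begin{lemma}\label{lem:dim}
For $d\ge2$, we have $V_d(n)\le n^2\,V_{d-1}(n)$ and
$A_d(n)\le n^2A_{d-1}(2n)$.
\end{lemma}

\begin{proof}
The first inequality follows from Lemma~\ref{lem:elim}. For the second, fix two
hyperplanes $f$ and $c$. Project their intersections with the other hyperplanes
to get an arrangement of at most $2n$ hyperplanes in $\reals^{d-1}$. Let $R$ be
derived from a cell with a floor in $f$ and a ceiling in $c$. No projected
hyperplane meets the interior of $R$, and every facet of $R$ lies in one. So $R$
is a cell of the projected arrangement, and different original cells give
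different $R$.
\end{proof}

The second recurrence lets us sum Lemma~\ref{lem:cayley} over the cells of an
arrangement with an additional weight. Let $H$ be a set of $n$ hyperplanes in
$\reals^{p+1}$, and let $L$ be one more hyperplane, with $H\cup\{L\}$ in general
position. Define $Z_p(n)$ as the maximum of
\[
  \sum_C m(C\cap L)\,\phi(C),
\]
where $C$ ranges over the cells of $H$, bounded or not, whose interior meets
$L$, and $\phi(C)$ is the number of faces of $C$. The proof below uses the
deletion method of Edelsbrunner, Seidel and Sharir \cite{ESS93}, in the manner
of \cite{AMS94,APS93}.

\begin{lemma}\label{lem:zone}
$Z_5(n)=O(n^5\log^2n)$.
\end{lemma}

\begin{proof}
For $p=1$ we have $m(C\cap L)\le2$, and the planar zone theorem \cite{ESS93}
gives $Z_1(n)=O(n)$.

Let $p\ge2$ and $K=1+\fl{(p+1)/2}$. A \emph{border} is a triple $(C,h,\Phi)$,
where $C$ is a cell as above, $h\in H$ supports a facet of $C\cap L$, and $\Phi$
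is a face of $C$ of codimension $K-1$. Let $B(n)$ be the maximum number of
borders. For $n>p$ all cells are simple and pointed, so
$\phi(C)\le2^{p+1}f_0(C)$. Hence $Z_p(n)=O(B(n))$ by (P3).

Say that a border \emph{uses} $h$ and the hyperplanes that contain $\Phi$. It
uses at most $K$ hyperplanes. Fix $g\in H$. Every border of $H$ that does not
use $g$ comes from a border $(C',h,\Phi')$ of $H\setminus\{g\}$, by restriction
to one side of $g$. The border $(C',h,\Phi')$ gives two borders only if $g$ cuts
both $\Phi'$ and the facet $C'\cap L\cap h$.

In that case $C'\cap g$ is a cell of the arrangement induced on $g$, and its
relative interior meets $L\cap g$. Moreover, $h\cap g$ supports a facet of
$C'\cap g\cap L$, and $\Phi'\cap g$ is a face of $C'\cap g$. These data
determine $(C',h,\Phi')$, so the case occurs at most $Z_{p-1}(n-1)$ times.
Summing over $g$, we get
\[
  (n-K)B(n)\le n\bigl(B(n-1)+Z_{p-1}(n-1)\bigr).
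\]
Since $(n-K)\binom nK=n\binom{n-1}K$, the ratio $B(n)/\binom nK$ grows by at
most $Z_{p-1}(n-1)/\binom{n-1}K$ in each step. Therefore
\[
  Z_p(n)=O\Bigl(n^K\Bigl(1+\sum_{j=K}^{n}\frac{Z_{p-1}(j)}{j^K}\Bigr)\Bigr).
\]
For $p=2,3,4,5$ we have $K=2,3,3,4$. We obtain in turn $O(n^2\log n)$,
$O(n^3\log^2n)$, $O(n^4\log^2n)$ and $O(n^5\log^2n)$.
\end{proof}

\section{Upper bounds}
\label{sec:ub}

We first need a bound in four dimensions that is linear in $|P|$. Its proof is a
variant of the analysis of superimposed convex subdivisions of $3$-space in
\cite{GHMS95}.

\begin{lemma}\label{lem:four}
Every $4$-polytope $P$ satisfies $V(P)=O(m(P)\,|P|)$.
\end{lemma}

\begin{proof}
Put $m=m(P)$, and let $R=\bar F\cap\bar G\subset\reals^3$ be a derived polytope.
Inside $\reals^3$, the words vertical, lower and upper refer to the next
coordinate.

The derived polygons of $R$ are the faces of the overlay of the projections of
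its lower and upper boundaries. A polygon with $r$ vertices has fewer than $r$
pieces. By Euler's formula,
\[
  V(R)=O(|R|+X(R)),
\]
where $X(R)$ counts transversal crossings between the relative interiors of a
projected lower edge and a projected upper edge. By Lemma~\ref{lem:cayley},
$\sum_R|R|=O(m^2)=O(m|P|)$. It remains to bound $\sum_RX(R)$.

Fix a lower edge $e$ of $R$, with projection $\bar e$. Over the relative
interior of $\bar e$, the upper boundaries of $\bar F$ and $\bar G$ are concave
piecewise linear functions. Let them have $\beta_F(e)$ and $\beta_G(e)$
breakpoints. The upper boundary of $R$ is their minimum, so it has at most
$\beta_F(e)+\beta_G(e)+1$ breakpoints there. Every crossing on $\bar e$ is one
of these. By symmetry, it suffices to show that $\sum_{R,e}\beta_F(e)=O(m|P|)$.

At a breakpoint counted by $\beta_F(e)$, the segment $\bar e$ leaves the
projection of an upper facet of $\bar F$. So the breakpoint lies on the
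projection of an edge $e'$ of that facet, and this projection is not parallel to
$\bar e$. Let $\Pi$ be the vertical plane through $e'$. It crosses the relative
interior of $e$ transversally. Hence $\Pi$ meets the interior of $R$, and
$e\cap\Pi$ is a vertex of the polygon $R\cap\Pi$. Given $R$ and $e'$, this
vertex determines $e$ and the breakpoint.

Now fix $F$ and $e'$, and let $R$ range over the derived polytopes with floor
$F$ whose interior meets $\Pi$. The polygons $R\cap\Pi$ are distinct regions of
linearity of the upper boundary function of $P$, restricted to the polygon
$\bar F\cap\Pi$. They are thus projections of distinct facets of one
$3$-polytope with $O(m)$ facets, and their numbers of vertices add up to $O(m)$.
There are at most $|P|$ pairs $(F,e')$, which finishes the proof.
\end{proof}

\begin{theorem}\label{thm:ub}
We have $V_d(n)=O(n^{d-1})$ for $2\le d\le6$, and $V_d(n)=O(n^{2d-7})$ for
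$d\ge6$. For $d\ge5$ we have $A_d(n)=O(n^{2d-5}\log^2n)$.
\end{theorem}

\begin{proof}
The case $d=2$ is clear. For $d=3$ we have $V(P)\le\sum_R|R|=O(n^2)$ by
Lemma~\ref{lem:cayley}. For $d=4$, Lemma~\ref{lem:four} gives $O(n^3)$. For a
$5$-polytope, Lemmas~\ref{lem:elim}, \ref{lem:cayley} and~\ref{lem:four} give
\begin{equation}\label{eq:five}
  V(P)=O\Bigl(m(P)\sum_R|R|\Bigr)=O\bigl(m(P)\,|Q(P)|\bigr),
\end{equation}
which is $O(n^4)$. For a $6$-polytope, apply \eqref{eq:five} to each derived
polytope. By Lemma~\ref{lem:twice}, the sum is $O(n^5)$. Lemma~\ref{lem:dim} now
gives $O(n^{2d-7})$ for all $d\ge6$.

Next, consider $n$ hyperplanes in $\reals^5$. Replace each hyperplane
$h(y,z)=0$ by the two hyperplanes $h(a,z)=0$ and $h(b,z)=0$ in $\reals^6$, and
let $L=\{a=b\}$. For a bounded cell $C$, the polytope $Q(C)$ is a cell of the
doubled arrangement. Its interior meets $L$, and $Q(C)\cap L$ is a copy of $C$.

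Translate the $2n$ hyperplanes by small generic amounts. The cells $Q(C)$ become
distinct cells $Q'(C)$. By (P2),
\[
  m(C)\le m(Q'(C)\cap L),\qquad |Q(C)|\le6!\,\phi(Q'(C)).
\]
Both $Q'(C)$ and $Q'(C)\cap L$ are simple, with no superfluous tight
inequalities. So a further small perturbation into general position does not
change their combinatorial types. By \eqref{eq:five} and Lemma~\ref{lem:zone},
\[
  \sum_CV(C)=O(Z_5(2n))=O(n^5\log^2n).
\]
Lemma~\ref{lem:dim} extends this to every $d\ge5$.
\end{proof}

\section{Lower bounds}
\label{sec:lb}

Both constructions are small deformations of a cube. The coordinates are
$y_1,\dots,y_k$, eliminated in this order, followed by a vector
$t\in\reals^{d-k}$. For each \emph{level} $l\in\{1,\dots,k\}$ and each
\emph{side} $\rho\in\{-1,+1\}$ there is a \emph{group} of $n$ rows
$g_{l,\rho,1},\dots,g_{l,\rho,n}$. The polytope $P$ is defined by these rows,
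together with $|y_l|\le3$ and $|t_r|\le T$ for a large $T$. It has at most
$2kn+2d$ facets.

A \emph{selection} chooses an index $i_{l,\rho}$ in each group. We eliminate
$y_1,y_2,\dots$ in turn, using the two selected rows of level $l$ for $y_l$. The
\emph{reduced form} $\bar g$ of a row $g$ of level $l$ is what remains of it
once $y_1,\dots,y_{l-1}$ have been replaced. Solving
$\bar g_{l,\rho,i_{l,\rho}}=0$ for $y_l$ gives an affine function
$\varphi_l^\rho$ of $y_{l+1},\dots,y_k$ and $t$.

Call the selection \emph{certified} if there is a point $t$, with all $|t_r|<T$,
such that the following hold for every group $(l,\rho)$ and all
$y_{l+1},\dots,y_k\in[-2,2]$:
\begin{enumerate}
\item[(i)] in each row of the group, each $y_m$ with $m<l$ has a non-zero
coefficient at the moment when it is eliminated, and the coefficient of $y_l$ in
the reduced form has sign $-\rho$;
\item[(ii)] $0<\rho\,\varphi_l^\rho<2$;
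\item[(iii)] $\bar g_{l,\rho,j}>0$ at $y_l=\varphi_l^\rho$, for every
$j\ne i_{l,\rho}$.
\end{enumerate}

\begin{lemma}\label{lem:cert}
$V(P)$ is at least the number of certified selections. The same lower bound
holds after any sufficiently small perturbation of the coefficients.
\end{lemma}

\begin{proof}
Fix a certified selection and its point $t$. After $l$ eliminations, the system
consists of the descendants of the rows of levels greater than $l$, and of some
other rows. We claim that these other rows are positive at $t$ for all
$y_{l+1},\dots,y_k\in[-2,2]$.

This is clear for $l=0$. By (ii), rows that had the property keep it after the
next substitution. The new ones are $\varphi_l^+-\varphi_l^-$ and the unselected
rows of level $l$, which have the property by (i), (ii) and (iii). This proves
the claim.

After $k$ eliminations, all rows are therefore positive at $t$. Apply
Lemma~\ref{lem:elim} for $l=k,k-1,\dots,1$, noting that at each step a
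full-dimensional solution set has an interior point with
$\varphi_l^-<\varphi_l^+$. It shows that the $k$ systems define a chain of
successively derived polytopes.

If two certified selections first differ at level $l$, then by (iii) they use
different facets of the same polytope at that level. So they give different
chains, and hence different cells. Finally, (i)--(iii) are strict inequalities
on compact sets. They depend continuously on the coefficients as long as the
signs in (i) are unchanged, so they survive small perturbations.
\end{proof}

Put $\lambda_a(u)=2au-a^2=u^2-(u-a)^2$. Among several values of $a$, the one
nearest to $u$ maximizes $\lambda_a(u)$. A group whose coefficients lie on the
parabola $(a,a^2)$ can thus read off the integer nearest to an affine function
$u$. To repeat this, we need a new affine function that runs through the same
range once for each integer already read. Repeated folding of this kind is
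familiar from deformed products \cite{AZ99} and from deep piecewise linear
networks \cite{Tel16}.

\subsection{Low dimensions}

The first construction gains one factor $n$ at each level, and two at the last.
It is optimal for $d\le6$.

\begin{lemma}\label{lem:low}
$V_d(n)=\Omega(n^{d-1})$ for every $d\ge2$.
\end{lemma}

\begin{proof}
For $d=2$, take a polygon in general position. For $d\ge3$, let $k=d-2$,
$M=64n^2$ and $Y_l^\rho=8n^2(1-\rho y_l)$. Define
\[
  u_1=t_1,\quad v_1=t_2,\qquad
  u_{l+1}=M(v_l-Y_l^-),\quad v_{l+1}=M(v_l-Y_l^+).
\]
The rows are
\[
  g_{l,-,i}=Y_l^--\lambda_i(u_l),\qquad
  g_{l,+,i}=
  \begin{cases}
    Y_l^+-\lambda_{i+1/2}(u_l),& l<k,\\
    Y_k^+-\lambda_i(v_k),& l=k.
  \end{cases}
\]
Consider the $n^{k+1}$ selections with $i_{l,-}=i_{l,+}=:i_l$ for all $l<k$.

No row of level $l$ involves $y_{l+1},\dots,y_k$. So each $\varphi_l^\rho$
depends on $t$ only, and substitutions do not change the coefficients of the
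remaining $y$'s. The function $v_l$ is strictly increasing in
$y_1,\dots,y_{l-1}$. The function $u_l$ is strictly increasing in
$y_1,\dots,y_{l-2}$ and strictly decreasing in $y_{l-1}$. Every row is strictly
decreasing in the function that it reads. This gives (i), and shows that the
substitutions turn $u_l$ and $v_l$ into functions $\bar u_l$ and $\bar v_l$ of
$t$ with
\[
  \bar u_{l+1}=M\bigl(\bar v_l-\lambda_{i_l}(\bar u_l)\bigr),\qquad
  \bar v_{l+1}=M\bigl(\bar v_l-\lambda_{i_l+1/2}(\bar u_l)\bigr).
\]
These relations are equivalent to
\[
  \bar u_l=i_l+\tfrac14+(\bar u_{l+1}-\bar v_{l+1})/M,\qquad
  \bar v_l=\lambda_{i_l}(\bar u_l)+\bar u_{l+1}/M.
\]
Start from $(\bar u_k,\bar v_k)=(i_{k,-},i_{k,+})$ and solve backwards for
$t=(\bar u_1,\bar v_1)$. By induction, $|\bar u_l|,|\bar v_l|\le4n^2$ for all
$l$, and $|\bar u_l-i_l-\frac14|\le\frac18$ for $l<k$.

So in every group the selected parameter $a$ is the unique nearest one to the
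value that is read, which gives (iii). The selected values of $\lambda$ are at
most $4n^2$ in absolute value, which gives (ii). All $n^{k+1}=n^{d-1}$
selections are certified.
\end{proof}

\subsection{High dimensions}

Convexity prevents constructions of the previous kind from passing $n^d$. If the
$2k$ functions $\varphi_l^\rho$ depend on $t$ only, and the rows of each group
have fixed signs, then the selections correspond to faces of a polyhedron of
dimension $2k+(d-k)<2d$, and (P1) applies.

We avoid this obstacle by using each selected row \emph{twice}. The $i$-th row
of level $l$ gets a tiny slope, proportional to $i$, in the direction
$y_{l+1}$. The values of $y_l$ over the floor and over the ceiling of $y_{l+1}$
then differ by a known multiple of $i$. A row of level $l+2$ copies one of these
values into $y_{l+2}$. The rows of level $l+3$ see the other value and subtract
the copy. They thus recover $i$, and go on to read the next digit of the same
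number. Since this takes three levels, and each level has two sides, six numbers
are being read at any time.

\begin{lemma}\label{lem:high}
$V_d(n)=\Omega(n^{2d-12})$ for every $d\ge9$.
\end{lemma}

\begin{proof}
Let $k=d-6$, and call the last six coordinates $t_{l,\rho}$, with $1\le l\le3$
and $\rho=\pm1$. Put $N=4(n+1)$ and $\tau_l=\tau^{2^l}$ for all integers $l$,
where $\tau>0$ is small. For $m<l$ define the \emph{pattern}
\[
  s(l,\rho;m)=
  \begin{cases}
    \rho,& l-m\equiv0,1,5\pmod 6,\\
    -\rho,& l-m\equiv2,3,4\pmod 6.
  \end{cases}
\]
Then
\begin{equation}\label{eq:pattern}
  s(l,\rho;m)=s(l-3,-\rho;m)\qquad\text{for }m<l-3.
\end{equation}
Define the affine functions
\begin{align*}
  L_{l,\rho}&=1-\rho y_l\quad(l\le2), &
  L_{l,\rho}&=(1-\rho y_l)+(1+\rho y_{l-2})\quad(l\ge3),\\
  u_{l,\rho}&=t_{l,\rho}\quad(l\le3), &
  u_{l,\rho}&=N\Bigl(u_{l-3,-\rho}-\frac{L_{l-1,\rho}}{2\tau_{l-3}}\Bigr)\quad(l\ge4).
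\end{align*}
With the convention $y_{k+1}=0$, the rows are
\begin{equation}\label{eq:rows}
  g_{l,\rho,i}=L_{l,\rho}
  +2n\tau_{l-2}\sum_{m<l}\bigl(1-s(l,\rho;m)\,y_m\bigr)
  -\tau_{l-1}\lambda_i(u_{l,\rho})
  -\rho\,\tau_l\,i\,y_{l+1}.
\end{equation}
We show that, for small $\tau$, all $n^{2k}$ selections are certified.

Fix a selection. Working downwards from $l=k$, put
\[
  \theta_{l,\rho}=i_{l,\rho}\quad(l>k-3),\qquad
  \theta_{l,\rho}=i_{l,\rho}+\theta_{l+3,-\rho}/N\quad(l\le k-3).
\]
Then $0\le\theta_{l,\rho}-i_{l,\rho}\le\frac14$. Our point is
$t_{l,\rho}=\theta_{l,\rho}$, $1\le l\le3$.

In the rest of the proof $n$ is fixed and $\tau\to0$. All values are taken at
this $t$, and all estimates are uniform while the variables not yet eliminated
range over $[-2,2]$. We prove the following by induction on $l$.
\begin{enumerate}
\item[(A)] In each row of the group $(l,\rho)$, the variable $y_m$, $m<l$, has a
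coefficient of sign $-s(l,\rho;m)$ when it is eliminated. It is therefore
replaced by $\varphi_m^{s(l,\rho;m)}$. In the reduced form, $y_l$ has
coefficient $-\rho+o(1)$.
\item[(B)] These substitutions turn $u_{l,\rho}$ into
$\bar u_{l,\rho}=\theta_{l,\rho}+o(1)$.
\item[(C)] The function $\varphi_l^\rho$ depends only on $t$ and $y_{l+1}$, and
its value is $\rho+o(1)$. For $l<k$, its slope in $y_{l+1}$ is
$-\tau_l\,i_{l,\rho}\,(1+o(1))$.
\end{enumerate}
Assume that (A)--(C) hold for all levels less than $l$.

\smallskip\noindent\emph{Proof of \textup{(A)}.}
Write $s_m=s(l,\rho;m)$ and $\kappa=2n\tau_{l-2}$. The function $u_{l,\rho}$
involves no $y_m$ with $m\ge l$, and its coefficients are $O(1/\tau_{l-3})$.
Also $\tau_{l-1}/\tau_{l-3}=o(\tau_{l-2})$. So the coefficient $a_m$ of $y_m$ in
\eqref{eq:rows} satisfies
\[
  a_m=-s_m\kappa(1+o(1))\quad(m<l,\ m\ne l-2),\qquad
  a_{l-2}=-s_{l-2}+o(1),\qquad a_l=-\rho.
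\]
Let $c_m$ be the coefficient of $y_m$ after $y_1,\dots,y_{m-1}$ have been
replaced. By (C), $c_1=a_1$ and
\[
  c_m=a_m+\mu_{m-1}c_{m-1},\qquad |\mu_{m-1}|\le n\tau_{m-1}(1+o(1)),
\]
where $\mu_{m-1}$ is the slope of the function substituted for $y_{m-1}$.

It follows that $c_m=-s_m\kappa(1+o(1))$ for $m\le l-3$, and that
$c_{l-2}=-s_{l-2}+o(1)$. Then $|\mu_{l-2}c_{l-2}|\le(\frac12+o(1))\kappa$, so
$c_{l-1}$ has sign $-s_{l-1}$ and size $O(\kappa)$. Finally,
$c_l=-\rho+o(1)$. (Terms with an index less than $1$ are absent.)

\smallskip\noindent\emph{Proof of \textup{(B)}.}
For $l\le3$ there is nothing to prove. Let $l=r+3$ and $i=i_{r,-\rho}$. Fix
$y_l\in[-2,2]$, and put $y_{r+2}=\varphi_{r+2}^{\rho}$. Assign
$y_{r+1},\dots,y_1$ in two ways. Following the pattern of the group
$(r+2,\rho)$ gives a point $p$, and following that of the group $(l,\rho)$ gives
a point $p'$. Since $s(l,\rho;r+2)=\rho$, we have
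$\bar u_{l,\rho}=u_{l,\rho}(p')$. The two points satisfy
\[
  p:\quad y_{r+1}=\varphi_{r+1}^{\rho},\ \ y_r=\varphi_r^{-\rho};
  \qquad\qquad
  p':\quad y_{r+1}=\varphi_{r+1}^{-\rho},\ \ y_r=\varphi_r^{-\rho}.
\]

The selected row of the group $(r+2,\rho)$ vanishes at $p$. By (B) and (C) for
the earlier levels, its last three terms in \eqref{eq:rows} are $o(\tau_r)$,
$O(\tau_{r+1})$ and $O(\tau_{r+2})$ at $p$. Hence $L_{r+2,\rho}(p)=o(\tau_r)$.

Passing from $p$ to $p'$ leaves $y_{r+2}$ fixed and changes $y_{r+1}$ by
$-2\rho+o(1)$. By (C), it changes $y_r$ by $2\rho\,\tau_r\,i\,(1+o(1))$.
Therefore
\[
  L_{r+2,\rho}(p')=2\tau_r\,i+o(\tau_r).
\]
By \eqref{eq:pattern}, the coordinates $y_1,\dots,y_{r-1}$ of $p'$ follow the
pattern of the group $(r,-\rho)$. So
$u_{r,-\rho}(p')=\theta_{r,-\rho}+o(1)$, by (B) for level $r$. We conclude that
\[
  \bar u_{l,\rho}=N(\theta_{r,-\rho}-i)+o(1)=\theta_{l,\rho}+o(1).
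\]

\smallskip\noindent\emph{Proof of \textup{(C)}.}
Replacing $y_m$ introduces only $y_{m+1}$ and $t$. So the reduced form of the
selected row involves only $y_l$, $y_{l+1}$ and $t$. Its coefficients of $y_l$
and $y_{l+1}$ are $-\rho+o(1)$ and $-\rho\tau_li_{l,\rho}$, which gives the
slope. If $l\ge3$, then $y_{l-2}$ is replaced by
$\varphi_{l-2}^{-\rho}=-\rho+o(1)$. Together with (B), this shows that the
reduced form equals $1-\rho y_l+o(1)$. Hence $\varphi_l^\rho=\rho+o(1)$, and the
induction is complete.

\smallskip
Conditions (i) and (ii) follow from (A) and (C). For (iii), write
$i=i_{l,\rho}$ and let $j\ne i$. All rows of a group undergo the same
substitutions, so by (B),
\[
  \bar g_{l,\rho,j}-\bar g_{l,\rho,i}
  =\tau_{l-1}\bigl[(j-\bar u_{l,\rho})^2-(i-\bar u_{l,\rho})^2\bigr]+O(\tau_l)
  \ge\tau_{l-1}\bigl(\tfrac12-o(1)\bigr)>0.
\]
There are finitely many selections, so one value of $\tau$ serves for all of
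them. Lemma~\ref{lem:cert} gives $V(P)\ge n^{2k}=n^{2d-12}$.
\end{proof}

For $d\le11$ the bound $\Omega(n^{2d-12})$ already follows from
Lemma~\ref{lem:low}, so it holds in every dimension $d\ge2$.

\subsection{Changing the coordinates}

One might hope to escape these examples by choosing the coordinate axes well.
For arrangements this is impossible.

\begin{lemma}\label{lem:frames}
For every $d\ge9$ there is an arrangement of $O(n)$ hyperplanes whose vertical
decomposition has at least $n^{2d-12}$ cells in every linear coordinate system.
\end{lemma}

\begin{proof}
Let $P$ be the polytope of Lemma~\ref{lem:high}. By Lemma~\ref{lem:cert},
$V(EP)\ge n^{2d-12}$ for all matrices $E$ close to the identity. The number $V$
is invariant under translations and under invertible upper triangular maps. The
latter preserve the successive vertical directions, and can only exchange floors
with ceilings.

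Let $\Lambda=\operatorname{diag}(\omega,\omega^2,\dots,\omega^d)$, with $\omega$
large. For each permutation matrix $\Pi$, take a homothetic copy of
$\Pi\Lambda P$. Place the $d!$ copies at generic points, and make them so small
that no facet hyperplane of one copy meets another copy. Each copy is then a
cell of the arrangement of all these hyperplanes.

Let the columns of a matrix $W$ be the new basis. By Gaussian elimination with
partial pivoting, $W=\Pi SU$, where $U$ is upper triangular and $S$ is unit
lower triangular with entries in $[-1,1]$. In the new coordinates, the copy
belonging to $\Pi$ is homothetic to
\[
  W^{-1}\Pi\Lambda P=(U^{-1}\Lambda)(\Lambda^{-1}S^{-1}\Lambda)P.
\]
The first factor is upper triangular. The second tends to the identity as
$\omega\to\infty$, uniformly in $S$. So, for one sufficiently large $\omega$ and
every $W$, this cell has at least $n^{2d-12}$ pieces.
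\end{proof}

Combining Theorem~\ref{thm:ub} with the results of this section, we arrive at
the full statement.

\begin{theorem}\label{thm:final}
Let $d$ be fixed.
\begin{enumerate}
\item[(a)] For $2\le d\le6$, $V_d(n)=\Theta(n^{d-1})$.
\item[(b)] For $d\ge6$, $V_d(n)=\Omega(n^{\max\{d-1,\,2d-12\}})$ and
$V_d(n)=O(n^{2d-7})$.
\item[(c)] For $d\ge5$, $A_d(n)=\Omega(n^{\max\{d,\,2d-12\}})$ and
$A_d(n)=O(n^{2d-5}\log^2n)$.
\end{enumerate}
The lower bounds are attained in general position. The lower bound in
\textup{(c)} is attained by one arrangement in all linear coordinate systems
simultaneously. The upper bounds need no assumption of general position.
\end{theorem}

\section{Summary and open problems}
\label{sec:concl}

The vertical decomposition of $n$ hyperplanes in $\reals^d$ has worst-case size
$n^{2d-\Theta(1)}$, and a single convex cell already requires this many pieces.
In particular, the factor $n^2$ that Lemma~\ref{lem:dim} pays for each dimension
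cannot be replaced by a smaller power of $n$. In five dimensions the size is
$n^5$ up to a factor $\log^2n$. For a single polytope we have the exact order of
growth up to dimension six.

We have not determined the additive constant in the exponent. Put
\[
  c_d=2d-\limsup_{n\to\infty}\frac{\log V_d(n)}{\log n}.
\]
By Lemma~\ref{lem:dim} this sequence is non-decreasing. It starts with
$c_2,\dots,c_6=3,4,5,6,7$ and never exceeds $12$. What is its limit? The first
undecided case is $V_7(n)$, which lies between $\Omega(n^6)$ and $O(n^7)$.

For arrangements, the bound $A_d(n)=O(n^{d+\varepsilon})$ is now known to hold
for $d\le5$ and to fail for $d\ge13$. It remains open for $6\le d\le12$. We also
do not know whether $A_5(n)=O(n^5)$. Both logarithms arise in the cases $p=2$
and $p=3$ of the recurrence in Lemma~\ref{lem:zone}, so $Z_3(n)=O(n^3)$ would
suffice.

\begin{thebibliography}{GHMS95}

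\bibitem[AES23]{AES23}
P.~K. Agarwal, E.~Ezra, and M.~Sharir.
Vertical decomposition in 3D and 4D with applications to line nearest-neighbor
searching in 3D. arXiv:2311.01597, 2023.

\bibitem[AES26]{AES26}
P.~K. Agarwal, E.~Ezra, and M.~Sharir.
Nearly-tight bounds for vertical decomposition in three and four dimensions.
arXiv:2605.09234, 2026.

\bibitem[AMS94]{AMS94}
B.~Aronov, J.~Matou\v{s}ek, and M.~Sharir.
On the sum of squares of cell complexities in hyperplane arrangements.
\emph{J. Combin. Theory Ser. A}, 65:311--321, 1994.

\bibitem[APS93]{APS93}
B.~Aronov, M.~Pellegrini, and M.~Sharir.
On the zone of a surface in a hyperplane arrangement.
\emph{Discrete Comput. Geom.}, 9:177--186, 1993.

\bibitem[AZ99]{AZ99}
N.~Amenta and G.~M. Ziegler.
Deformed products and maximal shadows of polytopes.
\emph{Contemp. Math.}, 223:57--90, 1999.

\bibitem[CEGS91]{CEGS91}
B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir.
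A singly exponential stratification scheme for real semi-algebraic varieties and
its applications. \emph{Theoret. Comput. Sci.}, 84:77--105, 1991.

\bibitem[DRS10]{DRS10}
J.~A. De~Loera, J.~Rambau, and F.~Santos.
\emph{Triangulations: Structures for Algorithms and Applications}.
Springer, 2010.

\bibitem[EHKS20]{EHKS20}
E.~Ezra, S.~Har-Peled, H.~Kaplan, and M.~Sharir.
Decomposing arrangements of hyperplanes: VC-dimension, combinatorial dimension,
and point location. \emph{Discrete Comput. Geom.}, 64:109--173, 2020.
arXiv:1712.02913.

\bibitem[ESS93]{ESS93}
H.~Edelsbrunner, R.~Seidel, and M.~Sharir.
On the zone theorem for hyperplane arrangements.
\emph{SIAM J. Comput.}, 22:418--429, 1993.

\bibitem[GHMS95]{GHMS95}
L.~J. Guibas, D.~Halperin, J.~Matou\v{s}ek, and M.~Sharir.
Vertical decomposition of arrangements of hyperplanes in four dimensions.
\emph{Discrete Comput. Geom.}, 14:113--122, 1995.

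\bibitem[HRS00]{HRS00}
B.~Huber, J.~Rambau, and F.~Santos.
The Cayley trick, lifting subdivisions and the Bohne--Dress theorem on zonotopal
tilings. \emph{J. Eur. Math. Soc.}, 2:179--198, 2000.

\bibitem[KKT12]{KKT12}
M.~I. Karavelas, C.~Konaxis, and E.~Tzanaki.
The maximum number of faces of the Minkowski sum of three convex polytopes.
arXiv:1211.6089, 2012.

\bibitem[Kol04a]{Kol04a}
V.~Koltun.
Almost tight upper bounds for vertical decompositions in four dimensions.
\emph{J. ACM}, 51:699--730, 2004.

\bibitem[Kol04b]{Kol04b}
V.~Koltun.
Sharp bounds for vertical decompositions of linear arrangements in four
dimensions. \emph{Discrete Comput. Geom.}, 31:435--460, 2004.

\bibitem[KT12]{KT12}
M.~I. Karavelas and E.~Tzanaki.
The maximum number of faces of the Minkowski sum of two convex polytopes.
In \emph{Proc. 23rd ACM-SIAM Symposium on Discrete Algorithms}, pages 11--28,
2012.

\bibitem[McM70]{McM70}
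P.~McMullen.
The maximum numbers of faces of a convex polytope.
\emph{Mathematika}, 17:179--184, 1970.

\bibitem[Sei95]{Sei95}
R.~Seidel.
The upper bound theorem for polytopes: an easy proof of its asymptotic version.
\emph{Comput. Geom.}, 5:115--116, 1995.

\bibitem[Tel16]{Tel16}
M.~Telgarsky.
Benefits of depth in neural networks.
In \emph{Proc. 29th Conference on Learning Theory}, pages 1517--1539, 2016.

\end{thebibliography}

\end{document}
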